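# The periodic orbits of the Lorenz equations are positive braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Birman and Williams showed that the periodic orbits of the geometric Lorenz model are closed positive braids, and hence fibered knots. For the Lorenz equations themselves this has been available only near the classical parameters, through Tucker's computer assisted proof. We prove it analytically for every Rayleigh number $\rho$, provided that $\sigma\ge 2\beta+3$. This range includes $\sigma=10$, $\beta=8/3$. No hyperbolicity is assumed. The proof rests on a quadratic cone that the flow preserves in backward time, after a change of time, on each side of the plane $x=0$.

## 1. Introduction

The Lorenz equations [Lor63] are

$$\dot x=\sigma(y-x),\qquad \dot y=\rho x-y-xz,\qquad \dot z=xy-\beta z. \tag{1}$$

Their periodic orbits are knots in $\mathbb R^3$, and one would like to know which knots these are.

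Birman and Williams [BW83] took up this question for the geometric model of the equations. They proved that its periodic orbits are closed positive braids, and deduced that they are fibered. Ghys [Ghy07] later found the same knots in the geodesic flow of the modular surface. Tucker [Tuc02] proved, with a computer, that the model describes the attractor of (1) near $(\sigma,\beta,\rho)=(10,8/3,28)$.

For larger $\rho$ the model no longer applies. One observes folds in the return map, stable orbits, period doubling, and orbits that spiral around the $z$ axis [Spa82]. There is no general reason for the knots to remain special, since there are simple ordinary differential equations whose periodic orbits realize every knot and link [GH96].

Analytic work on the knots of (1) has concentrated on showing that certain knots do appear. Pinsky [Pin23] realized the knots of the model at parameters with a heteroclinic trefoil, and Cholewa and Igra [CI25] studied nearby parameters. Hatoom [Hat24] constructed a model for a heteroclinic parameter near $\rho=85$ and proved that the knots of that model are positive, fibered and prime. These results do not restrict the other periodic orbits that the equations may have.

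Our main theorem applies to all periodic orbits of the equations, for all $\rho$. A braid is *positive* if it has a diagram in which all crossings are right handed.

**Theorem 1.1.** *Let $\beta>0$, $\sigma\ge2\beta+3$ and $\rho>0$.*

1. *A periodic orbit of (1) that does not meet the plane $x=0$ is unknotted.*
2. *A finite union of periodic orbits, each of which meets this plane, is isotopic to the closure of a positive braid. The braid has one strand for each passage from $x<0$ to $x>0$.*

**Corollary 1.2.** *For these parameters every periodic orbit is a fibered knot. If it is knotted, then it has nonzero signature and its mirror image is not a periodic orbit. In particular, for $\sigma=10$ and $\beta=8/3$ there is no value of $\rho$ at which the figure-eight knot or the left handed trefoil is a periodic orbit.*

The proof follows the flow from one passage through $x=0$ to the next. In Section 2 we find a cone condition that holds between passages. In Section 3 we use it to show that the passage map turns the level curves of an explicit function counterclockwise. In Section 4 we deduce the positivity of the braid.

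Quadratic cones are a known tool for competitive systems [OS00], and the argument for part (1) is the usual one for such systems [Hir90]. The final step, from a bound on tangent angles to a positive braid, is a version of a theorem of Wiest [Wie11]. To our knowledge, the cone for the Lorenz equations and the estimate of Section 3 are new.

## 2. A cone condition for the Lorenz equations

There are no periodic orbits for $\rho\le1$, so we take $\rho>1$. Put
$$\lambda=\sigma+1,\qquad B=2\sigma-\beta,\qquad \mu=\lambda+\beta .$$
The assumption on $\sigma$ gives
$$\tfrac32\lambda\le B<2\lambda,\qquad \beta\le\tfrac12\lambda,\qquad \sigma-1=B-\lambda+\beta\ge\tfrac12\lambda .$$
We use the standard variables
$$v=\dot x,\qquad u=x^2/2,\qquad w=\sigma z-u,\qquad a=u+w-\sigma(\rho-1).$$
The coordinates $(x,v,w)$ have the same orientation as $(x,y,z)$, and (1) becomes
$$\dot x=v,\qquad \dot v=-\lambda v-ax,\qquad \dot w=Bu-\beta w. \tag{2}$$
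Denote this vector field by $X$. The region $w>0$ is forward invariant and contains all periodic orbits. In view of the symmetry $(x,v,w)\mapsto(-x,-v,w)$, we work in $\{x\ge0,\ w\ge0\}$.

Set $\eta=v+\lambda x$ and introduce the time $\tau$ by $d\tau=x\,dt$. Then
$$u'=\eta-\lambda x,\qquad \eta'=-a,\qquad w'=Bx/2-\beta w/x .$$
For a vector $(U,H,W)$ in the coordinates $(u,\eta,w)$, define the form of signature $(2,1)$
$$G=U^2+2UW+H^2 .$$
A point lies *above* another if their difference has $G\le0$ and $W>0$. In that case $U\le0$.

**Proposition 2.1.** *Flow two points backward for the same time $\tau$, as long as both stay in $\{x>0,\ w\ge 0\}$. They may start in $\{x=0,\ v<0\}$. If the first starts above the second, then it stays above it, and $G<0$ and $U<0$ at all earlier times.*

*Proof.* Let $g=2/(x_1+x_2)$. This is the average of $1/x$ over the segment joining the two points. Let $h\ge0$ be the average of $w/x^3$. The difference of the two solutions satisfies
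$$U'=H-\lambda gU,\qquad H'=-U-W,\qquad W'=(Bg/2+\beta h)U-\beta gW .$$
Therefore
$$G'+\mu gG=\mu gH^2+\big((\sigma-1)g+2\beta h\big)U^2 .$$
The function $g$ is integrable up to the plane $x=0$, because $d\tau/x=dt$. So $e^{\mu\int g}G$ is strictly increasing, and $G<0$ at earlier times. This forces $UW<0$, and $W$ keeps its sign by continuity. ∎

*Proof of Theorem 1.1(1).* Suppose that two points of a periodic orbit in $x>0$ have the same $(x,v)$. One lies above the other, so $U<0$ at all earlier times. But $U$ is periodic with mean zero. Hence the orbit projects injectively to the $(x,v)$ plane, and is unknotted. ∎

### 2.1. Arches

An *arch* is an orbit segment in $w>0$ whose ends lie on $x=0$ and whose interior lies in $x>0$. It has $v>0$ at its *entry* and $v<0$ at its *exit*. In $x>0$ put
$$p=v/x,\qquad q=p+\lambda,\qquad n=-\dot p=pq+a .$$
Then
$$\dot u=2pu,\qquad \dot a=\dot w+2pu,\qquad \dot n=\dot a-(\lambda+2p)n. \tag{3}$$
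The value of $G$ on $X/x$ is $\Gamma=a^2+v^2+2p\dot w$, and
$$\dot\Gamma+\mu\Gamma=\mu a^2+(\sigma-1+\beta w/u)v^2 .$$
So $\Gamma$ changes sign at most once, from negative to positive.

At a zero of $v$ we have $\Gamma=a^2$. If also $a=0$, then $\ddot v=-x\dot w\neq0$, and $v$ has no earlier zero in $x>0$. On an arch such a point must therefore have $\dot w<0$, and it occurs at most once. We call it a *cusp*. All other zeros of $v$ on an arch are nondegenerate maxima or minima of $x$.

A *final descent* is an orbit segment in $w\ge0$ on which $x$ decreases from a nondegenerate maximum to $0$. Along it we write $s=-p$, which starts at $0$ and tends to $+\infty$.

**Lemma 2.2.** *On a final descent, $n>0$ whenever $s\ge\lambda$. If $\lambda u-\dot w>0$ at the maximum, then $\lambda u-\dot w>0$ and $n>0$ on the whole descent.*

*Proof.* We have $\Gamma>0$ on the descent. At a zero of $a$ this gives $\dot w<su$, hence $\dot a<0$. So once $a\le0$, it remains so.

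Suppose that $n\le0$ at a time when $s\ge\lambda$. Then $a\le0$ from that time on. While $s\ge\lambda$ we have $\dot a=(B-2s)u-\beta w<0$, so (3) keeps $n$ negative. While $0<s<\lambda$ we have $n=a-s(\lambda-s)<0$. Thus $s$ decreases from then on, which is impossible.

Let $\chi=\lambda u-\dot w$. Then $\dot\chi+\beta\chi=(\beta\lambda+2(B-\lambda)s)u>0$, so $\chi$ stays positive. When $s=\lambda$ we have $a=n>0$, so $a>0$ at all earlier times of the descent. At a zero of $\dot a=(\lambda-2s)u-\chi$ we have $s<\lambda/2$, and therefore
$$\ddot a=-2u\big(a+s(\sigma-1-s)\big)<0 .$$
The derivative of $ue^{\lambda t}n$ is $ue^{\lambda t}\dot a$, so this function has no local minimum before $s$ reaches $\lambda$. It is positive at both ends of that interval, and hence throughout. ∎

### 2.2. Planes along an orbit

By a *plane* along an orbit we mean a field of tangent planes that contain $X$ and are invariant under the linearized flow. In the variables $(L,P,W)=(\delta u/u,\delta p,\delta w)$ the linearized flow is
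$$\dot L=2P,\qquad \dot P=-(\lambda+2p)P-uL-W,\qquad \dot W=BuL-\beta W. \tag{4}$$
A plane is *vertical* at a given time if it contains $\partial_w$. Otherwise it has an equation $ZL+JP+W=0$, and it contains $X$ exactly when
$$nJ=\dot w+2pZ=\dot a+2p(Z-u). \tag{5}$$
With $\Lambda=2p+\lambda-\beta-2J$, invariance means that
$$\dot Z=(u-Z)J-Bu-\beta Z,\qquad \dot J=\Lambda J+J^2-2Z. \tag{6}$$
In particular,
$$\tfrac{d}{dt}(Z-u)=-(\beta+J)(Z-u)-2(\sigma+p)u. \tag{7}$$

Put $K=pJ$. The vectors of the plane with $\delta x=0$ satisfy $K=-v\,\delta w/\delta v$, and
$$\dot K=\dot w-\mu K-K(K+2a)/p. \tag{8}$$
This equation is regular at the ends of an arch, where $K=2Z$ in the limit. It shows that a plane can pass through the vertical only with $K\to-\infty$ when $v>0$, and only with $K\to+\infty$ when $v<0$.

For $p\ne0$ the nonvertical planes are parametrized by $K$. At a nondegenerate maximum they all have $J=\dot w/a$, and are parametrized by $Z$. By (5), the two orderings agree near the maximum. Distinct planes never cross.

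Finally, put
$$I=2q-J,\qquad N=4Z-2u-IJ .$$
Then $p^2N=K(K+2a)-v^2-2p\dot w$, and (5) and (6) give
$$\dot N=\Lambda N-\mu J^2-2(\sigma-1)u-2\beta w. \tag{9}$$

**Lemma 2.3.** *A nonvertical plane contains vectors with $G<0$ if and only if $N>0$. If $N\le0$ at some time, then the plane is nonvertical and has $N<0$ at all later times in $x>0$.*

*Proof.* The form dual to $G$ takes the value $N/(2u)$ on the covector $ZL+JP+W$. This proves the first statement.

If $\dot\psi=(J+\beta)\psi$, then $\psi\cdot(Z,J,1)$ solves the adjoint of (4). The quantity $\psi^2N$ is a quadratic form in this solution, and is nonnegative when the plane is vertical. By (9), $e^{-\int(2p+\mu)}\psi^2N$ is strictly decreasing. ∎

## 3. The rotation along an arch

On the plane $x=0$, away from $v=0$, define
$$F=a+\tfrac12\lambda^2+\sqrt{(a+\tfrac12\lambda^2)^2+v^2},\qquad K^*=v^2/F .$$
Thus $K^*$ is the positive root of
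$$K(K+2a+\lambda^2)=v^2,$$
and it is the value of $K$ for a plane tangent to the level curve of $F$.

**Proposition 3.1.** *Consider an arch with one maximum and no cusp, and the plane with $K=K^*$ at its entry. Suppose that this plane is nonvertical up to and including the maximum. Then it is nonvertical on the whole arch, and $K<K^*$ at the exit.*

We confine the plane by a sequence of barriers, most of which come from one computation. For constants $C$ and $d$, and at times when $n>0$, put
$$\chi=Cu-\dot w,\qquad b=\chi/n,\qquad \hat J=J+b,\qquad Y=K+2a+2d,$$
$$Q=N-bI+2d\hat J/p=4Z-2u-\hat J(I-2d/p).$$
By (5), $n\hat J=2pZ+Cu$. Also $Y=2n-pI+2d$. It follows that
$$p^2Q=(K+pb)Y-2up(p+C). \tag{10}$$

**Lemma 3.2.** *Suppose that $Q=0$ and $Y>0$, and put $\nu=Y/n$ and $f=Z/u-\frac12$. Then*
$$\hat J=\frac{2u(p+C)}{Y},\qquad f=\frac{(p+C)(2-\nu)}{2p\nu},$$
*and, with $E=\frac12(\nu-1)+(3-\nu)f$,*
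$$-\frac{\dot Q}{2u}=\Big(\mu-\frac{2d}{p}\Big)\frac{(p+C)J}{Y}+bE+\beta\Big(1+\frac{C(2-\nu)}{2p}\Big)+(B-C)\nu+C-\lambda-\frac{dC}{p^2}. \tag{11}$$
*For $d=0$ these formulas extend to $p=0$, since $(2-\nu)/p=I/n$.*

*Proof.* The first two formulas restate $Q=0$. Let $\vartheta=\dot\chi+\beta\chi=(\beta C-2(B-C)p)u$. From (3), (5) and (6),
$$\dot b-\Lambda b=\frac{\vartheta}{n}+bJ+\frac{2pb(Z-u)}{n},\qquad \dot I=2Z-2n-(I-\mu)J .$$
Combine these with (6), (9) and $\beta w-\chi=(B-C)u$. Writing $I_d=I-2d/p$, we obtain
$$\Lambda Q-\dot Q=\Big(\mu-\frac{2d}p\Big)J\hat J+2b\Big(\frac{pI_d}{n}(Z-u)+Z\Big)+\frac{\vartheta I_d}{n}+2(\sigma-1+B-C)u-\frac{2dCu}{p^2}.$$
Substituting $pI_d/n=2-\nu$ gives (11). ∎

### 3.1. The ascent

In the next three lemmas, the arch and the plane are those of Proposition 3.1, and we take $C=\lambda$ and $d=0$.

**Lemma 3.3.** *At the maximum, either $N\le0$, or else $\chi>0$, $I>0$ and $Q\le0$.*

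*Proof.* Assume that $N>0$ at the maximum. By Lemma 2.3, $N>0$ on the whole ascent.

Since $n$ may vanish on the ascent, we modify $b$ where $a<0$. Put $a_+=\max(a,0)$, $a_-=\min(a,0)$ and
$$b=\chi/(pq+a_+),\qquad Q=N-bI .$$
Then
$$p^2Q=(K+pb+2a_-)(K+2a_+)-2upq .$$
Let $K_b$ be the larger root of this expression. Both factors are positive at $K_b$. At the entry, $\chi=\beta w>0$ and $K_b(K_b+2a)=v^2$, so $K<K_b$ there.

We claim that $K<K_b$ as long as $\chi>0$. At a first contact we have $bI=N>0$, so $I>0$. It suffices to show that $\dot Q<0$ there. If $a=0$, the appropriate case below gives the left derivative.

*The case $a\ge0$.* Here Lemma 3.2 applies, with $0<\nu<2$. Put $\kappa=q/p\ge1$. Then
$$f=\frac{\kappa(2-\nu)}{2\nu},\qquad \frac qY=\frac{2f}I,\qquad 1+\frac{\lambda(2-\nu)}{2p}\ge\nu f .$$
Hence
$$-\frac{\dot Q}{2u}\ge\frac{2\mu fJ}{I}+bE+\beta\nu f .$$
If $J<0$, then $|J|<b$, and $I=2q+|J|\ge 2\lambda\ge4\beta$. So, whatever the sign of $J$,
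$$\frac{2\lambda fJ}{I}\ge-bf,\qquad \frac{2\beta fJ}{I}+\beta\nu f\ge-\frac{(2-\nu)bf}{4}.$$
Therefore
$$-\frac{\dot Q}{2u}\ge b\Big(\frac{\nu-1}2+\frac34(2-\nu)f\Big)\ge b\,\frac{7\nu^2-16\nu+12}{8\nu}>0 .$$

*The case $a\le0$.* Now $J>0$, so $I<2q$. Also $p\hat J>2|a|$, where $\hat J=J+b$. The computation in Lemma 3.2, with $pq$ as the denominator of $b$, gives
$$-\dot Q=\mu J\hat J+b\Big[IJ+|a|\Big(2-\frac Iq\Big)+2Z-\frac{|a|I}{p}\Big]+\frac{\vartheta I}{pq}+2(\sigma-1+B-\lambda)u .$$
The bracket is positive, because $2Z=u+\hat JI/2>|a|I/p$. Moreover $\vartheta I/(pq)\ge-4(B-\lambda)u$, which is outweighed by the last term. This proves the claim.

Suppose that $\chi$ vanishes before the maximum. At its first zero, $K\le K_b$, and the plane with $K=K_b$ has $N=0$. By Lemma 2.3 that plane has $N<0$ at the maximum. Our plane has no larger value of $Z$ there, so it has $N<0$ as well. This contradicts our assumption.

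Thus $K<K_b$ on the whole ascent. Near the maximum $K+2a>0$, and so $Q\le0$. At the maximum we obtain $0<N\le bI$, which gives $\chi>0$ and $I>0$. ∎

The term $\lambda^2$ in the equation for $K^*$ is there for the sake of the next lemma.

**Lemma 3.4.** *At the maximum, $Z\le u$.*

*Proof.* Suppose not. By (7), $Z>u$ on the whole ascent. It follows that $n>0$ there: at a last zero of $n$ we would have $\dot a=\dot n\ge0$, contradicting (5).

Let the entry be at $t=0$, and denote values there by the subscript $0$. Put $\bar a=a_0+Z_0$. The condition $2Z_0=K^*$ reads
$$v_0^2/2=(2\bar a+\lambda^2)Z_0. \tag{12}$$

Take the solution of the linearized flow that starts with $\delta x=0$, $\delta v=v_0/2$, $\delta w=-Z_0$. It lies in our plane, and $L\to1$ and $uP\to0$ as $t\to0$. Put $D=uL+W$. Then
$$\tfrac d{dt}(ue^{\lambda t}P)=-ue^{\lambda t}D,\qquad (Z-u)L+JP+D=0 .$$
Since $D(0)<0$, $P$ is initially positive. At a first zero of $P$, the first identity would give $D\ge0$ and the second $D<0$. So $P>0$ and $L\ge1$ up to and including the maximum.

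By (5), $(Z-u)(nL+2pP)=-\dot aP-nD$. At any time when $\dot a\ge0$, this gives $Z-u\le-D$, and so $Z\le-W$. Now $W$ can only cross zero upward, and $\dot W\ge Bu$ while $W<0$. Hence
$$u<Z\le Z_0-B\int_0^tu\qquad\text{whenever }\dot a\ge0. \tag{13}$$
Since $a-a_0\le u+B\int_0^tu$, it follows that $a\le\bar a$ on the whole ascent. In particular $\bar a>0$.

The function $\eta^2/2+\bar au=u(q^2+\bar a)$ has derivative
$$(\bar a-a)x\eta-2\bar a\lambda u\ge-2\bar a\lambda u .$$
Integrating, and using (12) and (13), we find that
$$Z\le u\,\frac{q^2+\bar a}{2\bar a+\lambda^2}\qquad\text{whenever }\dot a\ge0. \tag{14}$$
This also holds in the limit $t\to0$. At the maximum $q=\lambda$, so (14) would give $Z<u$. Hence $\dot a<0$ at the maximum.

Then $\dot w<0$ at the maximum. Since $e^{\beta t}\dot w$ decreases on the descent, $\dot a<0$ on all of the descent. When $s$ first reaches $\lambda/2$ we have $n\ge0$, that is, $a\ge\lambda^2/4$. Let $t_1$ be the last time on the ascent with $\dot a\ge0$, or $t_1=0$ if there is none. From $t_1$ to the maximum, $a$ decreases and is at least $\lambda^2/4$. On this interval put
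$$M=2a+\lambda^2,\qquad Z_1=u(q^2+a)/M .$$
The ratio $(q^2+a)/M$ decreases with $a$, so (14) gives $Z\le Z_1$ at $t_1$. Furthermore,
$$\dot Z\le-Bu+\frac{|\dot a|(Z-u)}{n},\qquad \dot Z_1=-\frac{2a\lambda u}{M}+\frac{|\dot a|\,u(2q^2-\lambda^2)}{M^2}.$$
Thus $\dot Z<\dot Z_1$ whenever $Z=Z_1$, because
$$n(2q^2-\lambda^2)-M(q^2-a-\lambda^2)=2a^2+2a\lambda^2+p(2p^3+6\lambda p^2+4\lambda^2p-\lambda^3)\ge\frac{\lambda^4}2-\frac{\lambda^4}{16}>0 .$$
So $Z\le Z_1<u$ at the maximum, a contradiction. ∎

### 3.2. The descent

**Lemma 3.5.** *The plane is nonvertical until $s=\lambda$. At that time, either $N\le0$, or else $Z\le u/2$ and $J\le0$.*

*Proof.* If $N\le0$ at some time, we are done by Lemma 2.3. Otherwise, Lemmas 3.3 and 3.4 give
$$Q\le0,\qquad Z\le u,\qquad I>0 \tag{15}$$
at the maximum, and Lemma 2.2 gives $n>0$ and $b>0$ on the descent. We show that (15) persists. Together with (5), these inequalities keep $Z$ and $J$ finite.

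If $I$ reached $0$ while $Q\le0$, we would have $N\le0$. So $I$ stays positive, $Y=2n+sI>0$, and $\nu\ge2$. With $f=Z/u-\frac12$, the inequality $Q\le0$ is equivalent to
$$f\le qI/(2Y).$$
By (7), $Z\le u$ persists while $s<\sigma$. For $s\ge\lambda/2$ it follows from $Q\le0$, since $qI/(2Y)\le q/(2s)\le\frac12$, with strict inequality overall.

It remains to check that $\dot Q<0$ when $Q=0$. Then $0\le f\le\frac12$, so
$$E=(\nu-2)(\tfrac12-f)+\tfrac12+f\ge\tfrac12+f,$$
and (11) reads
$$-\frac{\dot Q}{2u}=\frac{\mu qJ}{Y}+bE+\beta\Big(1+\frac{\lambda I}{2n}\Big)+(B-\lambda)\nu .$$
This is positive if $J\ge0$. If $J<0$, then $|J|\le b$ and $I=2q+|J|$. Hence
$$\frac{\lambda q}{Y}=\frac{q^2}Y+\frac{sq}{Y}\le f+\frac12\le E,\qquad \frac{q|J|}{Y}\le\frac{\lambda I}{2n},$$
and the sum is again positive.

When $s=\lambda$ we have $q=0$, so (15) gives $f\le0$ and $J=-I<0$. ∎

**Lemma 3.6.** *Consider any plane along any final descent. Suppose that, when $s=\lambda$, either $N\le0$, or else $Z\le u/2$ and $J\le0$. Then the plane stays nonvertical, and $K<K^*$ at the exit.*

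*Proof.* By Lemma 2.2, $n>0$ and $s$ increases from now on. At $s=\lambda$, the inequality $N\le0$ implies $4Z-2u\le-J^2$. So in both cases the plane starts in the set
$$\{Z\le u/2\}\cap\big(\{J\le0\}\cup\{N\le0\}\big).$$
This set is invariant for $\lambda\le s\le B$. Indeed, at its points with $J=0$ we have $N\le0$, which persists. At its points with $Z=u/2$ we have $N=J(J-2q)$ and $q\le0$. Hence $J\le0$ there, and
$$\tfrac d{dt}(Z-u/2)=-u\,(B-s+\beta/2-J/2)<0 .$$
Therefore $Z<u/2$ when $s=B$.

For $s\ge B$ take $C=B$ and $d=\lambda^2/2$, so that $b=\beta w/n\ge0$. Let $K_b$ be the larger root of (10). At $s=B$ we have $K+pb=B^2(2Z-u)/n<0$, so $K<K_b$. At the exit, $K_b\to K^*$.

We show that $\dot Q<0$ at $K=K_b$ for $s>B$. There $Y>0$ and $K>sb$. Put $\kappa=1-B/s\in(0,1)$. The term of (11) with the factor $\beta$ is nonnegative, so
$$-\frac{\dot Q}{2u}\ge\frac{\lambda\kappa K}{Y}+bE+B-\lambda-\frac{B\lambda^2}{2s^2},\qquad E=\frac{\nu-1}2+\frac{\kappa(\nu-2)(\nu-3)}{2\nu}.$$
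Since $B-\lambda-\lambda^2/(2B)>0$, we are done if $E\ge0$.

Suppose that $E<0$. Then $\nu<1$. Also $\kappa<1/12$, since otherwise $24\nu E\ge13\nu^2-17\nu+6>0$. Moreover,
$$E\ge\kappa-\tfrac12\ge-B/(2s),\qquad\text{and so}\qquad bE\ge-BK/(2s^2).$$
Put $K_1=2s(s-\lambda)-\lambda^2$. Then $K_1\ge2s^2/9$, because $s\ge3\lambda/2$. Also $K_1-K=2n-Y>Y$. The estimate becomes
$$-\frac{\dot Q}{2u}\ge\lambda\kappa\Big(\frac KY-1\Big)+\frac{B(K_1-K)}{2s^2}.$$
This is positive if $K\ge Y$. If $K<Y$, then $K_1-K>K_1/2\ge s^2/9$, and the right side exceeds $-\lambda/12+B/18\ge0$.

So $K_b$ is a supersolution of (8). The plane that starts on $K_b$ at $s=B$ exits with $K\le K^*$, and our plane lies strictly below it. ∎

Proposition 3.1 now follows from Lemmas 3.5 and 3.6.

## 4. The periodic orbits as braids

Using the symmetry, identify both half planes $\{x=0,\ \pm v>0\}$ with one half plane $\Sigma$, with coordinates $(|v|,w)$. The pair $(F,-|v|)$ is another global system of coordinates on $\Sigma$, with the same orientation.

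Let $\mathcal D\subset\Sigma$ be the open set of exits of arches. Sending the exit of an arch to its entry defines an orientation preserving embedding $\Psi:\mathcal D\to\Sigma$.

**Lemma 4.1.** *The set $\mathcal D$ is preserved by increasing $F$ and by decreasing $|v|$, each with the other held fixed. In particular, it is connected.*

*Proof.* We use two facts about a backward orbit that stays in $\{x>0,\ w\ge0\}$ forever. First, $a$ cannot tend to $+\infty$, since Sturm comparison in (2) would then give a zero of $x$. Second, if $u$ is bounded, it follows that $w$ is the bounded solution of $\dot w=Bu-\beta w$.

*Step 1.* Let $m$ be a point of $\{x>0\}$ or of $\{x=0,\ v<0\}$ that lies above a point of an arch. We claim that its backward orbit reaches $x=0$ within $w>0$. By Proposition 2.1, along this backward orbit $x$ is bounded, $w$ is bounded away from $0$, and $\int x\,dt$ is finite. If it never reached $x=0$, the second fact would give $w\to0$. This proves the claim, and hence the statement about increasing $F$.

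*Step 2.* Move a point of $\mathcal D$ along a level curve of $F$ with $|v|$ decreasing, and suppose that $e$ is the first point outside $\mathcal D$. By continuity, the backward orbit of $e$ has $w\ge0$ as long as $x>0$.

This orbit cannot have $v\le0$ for all negative times. If it did, the two facts would make it converge to the equilibrium in $x>0$. The characteristic polynomial at that equilibrium has positive coefficients, so it has no root in $[0,\infty)$. An orbit converging to it in backward time must therefore spiral, and $v$ changes sign. By Section 2.1, it follows that $e$ is the end of a final descent from a nondegenerate maximum $m$.

*Step 3.* Consider the sector of tangent directions at $e$ between $\partial_w$ and the direction of motion along the level curve. These directions have $K\ge K^*$ or are vertical. Carry them back to $m$. By Lemmas 2.3 and 3.6, each spans with $X$ a plane that is vertical or has $N>0$. Since $G(X)>0$ at $m$, each of these planes contains vectors with $G<0$, and the line of $X$ separates those with $W>0$ from those with $W<0$.

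The vector $\partial_w$ is carried to the side with $W>0$, as one sees by applying Proposition 2.1 to nearby exit points on a vertical line. By continuity the same holds for the whole sector. Hence $m$ lies above a point of an arch that ends slightly earlier on the level curve. Step 1 now gives $e\in\mathcal D$, a contradiction. ∎

We next measure how far the flow turns the tangent directions of $\Sigma$. Along an arch without a cusp, frame the normal bundle by a horizontal vector pointing to the left of the projection to the $(x,v)$ plane, followed by $\partial_w$. Choose the horizontal vector to be $\partial_{|v|}$ at both ends.

Let $\varphi\in\mathbb R$ be the continuous angle, in this frame, of a vector carried by the flow. The vertical planes correspond to $\varphi\in\pi/2+\pi\mathbb Z$, and between these values $\varphi$ decreases with $K$. If the arch has $k$ maxima, define
$$\Phi(\varphi_{\rm entry})=\varphi_{\rm exit}+2\pi(k-1).$$
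This is an increasing map of $\mathbb R$ that commutes with translation by $\pi$. Let $\alpha\in(-\pi/2,0)$ be the angle of the level curves of $F$ in $\Sigma$.

**Proposition 4.2.** *The map $\Phi$ extends continuously to all arches, and $\Phi(\alpha_{\rm entry})>\alpha_{\rm exit}$ on every arch.*

*Proof.* Near a cusp, the projection of a nearby arch has the form $(x_0+ct^3/3-\varepsilon t,\ ct^2-\varepsilon)$ to leading order, with $c>0$. As $\varepsilon$ becomes positive, the arch gains a maximum and its projection gains a kink. The earlier strand of the kink is the upper one, because $\dot w<0$, so the crossing is right handed. Such a Reidemeister move decreases the twisting relative to our frame by $2\pi$. The term $2\pi(k-1)$ compensates for this, which proves continuity.

Now take an arch without a cusp, and start with $\varphi=\alpha$. By (8), during the first ascent $\varphi$ can cross the vertical values only upward. So $\varphi\ge-\pi/2$ at the first maximum. The inequality is strict, since it also holds for a slightly smaller initial angle.

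At this maximum there is a plane with $N<0$; take $Z$ very negative. By Lemma 2.3 it never becomes vertical. We use its lifts for comparison.

If $k\ge2$, compare with the lift in $(-3\pi/2,-\pi/2)$. This gives $\varphi_{\rm exit}>-3\pi/2$, and hence $\Phi(\alpha)>\pi/2$. An arch with a cusp is a limit of such arches, so for it $\Phi(\alpha)\ge\pi/2$.

If $k=1$ and $\varphi\ge\pi/2$ at the maximum, compare with the lift in $(-\pi/2,\pi/2)$. By Lemma 3.6 that lift exits at an angle greater than $\alpha$, and so does ours.

The remaining case is Proposition 3.1. ∎

Let $\gamma\subset\mathcal D$ be an embedded arc with finitely many marked points and a continuous tangent angle $\theta$. Give the arc $\Psi(\gamma)$ the tangent angle $\Phi^{-1}(\theta)$.

**Lemma 4.3.** *Consider an isotopy of arcs in $\Sigma$ from $\Psi(\gamma)$ to $\gamma$ that matches the marked points and these real valued angles. The arches ending at the marked points form a tangle that is isotopic in $\{x\geq 0\}$, with its ends fixed, to the braid about the $z$ axis traced by the marked points.*

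*Proof.* The space of embedded arcs in the plane deformation retracts onto the circle of directions. So the braid does not depend on the choice of isotopy.

The arches ending on $\gamma$ form an embedded band. Moving $\gamma$ inside $\mathcal D$ moves this band by an isotopy. It changes the tangle and the braid by composition with the same two braids at their ends. By Lemma 4.1 we may therefore replace $\gamma$ by a very short arc anywhere in $\mathcal D$.

Choose it at a point with $w$ very large. The arch ending there is close to half a harmonic oscillation, so it has one maximum and an embedded projection. The thin band along it is isotopic to a band along a half circle about the $z$ axis, twisted by $\varphi_{\rm exit}-\varphi_{\rm entry}$. This is the required braid. ∎

The last ingredient concerns arcs in the plane. It is a form of the result of [Wie11], and we prove the version that we need.

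**Lemma 4.4.** *Let $\gamma\subset\mathbb R^2$ be an embedded arc with a continuous tangent angle $\theta<\pi/2$, and with marked points whose abscissae are distinct. Then $\gamma$ is isotopic to an arc with $|\theta|<\pi/2$, in such a way that the marked points trace a positive braid.*

*Proof.* We may take $\gamma$ to be polygonal, with no vertical edges and with the marked points among its vertices. Label each edge by the integer nearest to $\theta/\pi$. All labels are at most $0$. Suppose that the smallest label is $j<0$. We show how to increase it.

Draw vertical lines through all vertices, and subdivide $\gamma$ where it meets them. Form a directed graph with the following arrows:

- upward between consecutive points of $\gamma$ on each vertical line;
- rightward along the edges labelled $j$;
- leftward along the edges labelled $0$.

This graph has no directed cycle. Indeed, a shortest cycle is a simple polygon. If it runs counterclockwise it turns downward at its leftmost point, and otherwise it turns downward at its rightmost point. No vertical arrow points down, so this turn happens at a vertex of $\gamma$ between edges labelled $0$ and $j$. Thus $j=-1$, and $\theta$ passes through $-\pi/2$ at this vertex. In that situation the edge labelled $0$ is the lower one at a left fold and the upper one at a right fold. The cycle needs the opposite in both cases.

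We can therefore assign distinct new heights to the vertices, increasing along all arrows. Move the vertices vertically to these heights. This is an isotopy that creates no crossings and keeps all labels. Afterwards the edges labelled $j$ have positive slope and those labelled $0$ have negative slope, so $j\pi<\theta<0$ everywhere.

Now rotate the plane counterclockwise by $\pi/2$. This creates only positive crossings, and puts all labels in $[j+1,0]$. After finitely many repetitions all labels are $0$. ∎

*Proof of Theorem 1.1(2).* The link meets the plane $x=0$ transversally, since the $z$ axis is invariant. Its part in $x\ge0$ is a finite union of arches, and by symmetry the same is true of its part in $x\le0$. We measure angles in the coordinates $(F,-|v|)$, in which the angle $\alpha$ becomes $-\pi/2$.

By Lemma 4.1 there is an arc $\gamma\subset\mathcal D$ through the exits of the arches in $x\geq 0$ with tangent angle $|\theta|\le\pi/2$. It visits the exits in order of increasing $F$, and those on one level curve in order of increasing $|v|$. By Proposition 4.2, the tangent angle of $\Psi(\gamma)$ is strictly less than $\pi/2$. Choose such an arc for the other half of the link as well.

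Replace $F$ by $F+\varepsilon|v|$, with $\varepsilon>0$ small. The strict inequalities persist, and we may now assume that $|\theta|<\pi/2$ on both arcs. Identify $\Sigma$ with $\mathbb R^2$, preserving orientation, so that the level curves of this function are the vertical lines.

Lemma 4.4 moves $\Psi(\gamma)$ to a graph through a positive braid. This graph can be moved to $\gamma$ through graphs, which creates no crossings. By Lemma 4.3, the half of the link in $x\ge0$ is a positive braid about the $z$ axis. The same holds in $x\le0$, with respect to the same coordinates on $\Sigma$. The link is the closure of the product of these two braids. ∎

*Proof of Corollary 1.2.* A knot that is the closure of a positive braid is fibered [Sta78]. If it is nontrivial, its signature is nonzero, and the sign is the same for all such knots [Rud82]. Taking the mirror image reverses this sign. The figure-eight knot has signature zero, and the left handed trefoil is the mirror image of a closed positive braid. ∎

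**Remark 4.5.** Proposition 2.1, and with it Theorem 1.1(1), needs only $\sigma>1$ and $2\sigma>\beta$. The stronger condition $\sigma\ge2\beta+3$ enters through Lemma 2.2 and the estimates of Section 3, and we do not know whether Theorem 1.1(2) fails without it. The knots of the geometric model are also known to be prime. Our method does not decide whether this remains true for the equations at all $\rho$.
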